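# Collapse of the spread-out self-avoiding walk at every attraction above the Flory θ-point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the strictly self-avoiding walk on $\mathbb Z^d$, $d\ge2$, with steps and attractive contacts of range $L$. The attraction $\gamma$ is normalised so that Flory–Huggins theory places the $\theta$-point at $\gamma=1$. We prove that for every $\gamma>1$ the walk is collapsed once the range is large and fixed. A walk of $n$ monomers has diameter $n^{1/d+o(1)}$, and the partition function has a correction of surface order. At the critical point the susceptibility is finite and the two-point function decays exponentially. The proof is a contour argument in which an entropy inequality replaces any expansion for the dense phase.

## 1. The model and main result

A linear polymer is expected to shrink from an open coil to a compact globule when the attraction between its monomers passes a threshold, the $\theta$-point. The standard lattice model is a self-avoiding walk with a reward for contacts. For a weakly self-avoiding version on $\mathbb Z^4$, Bauerschmidt, Slade and Wallace [1] proved that a very small reward leaves the critical behaviour unchanged. They singled out the predicted phase diagram as a major open problem.

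This paper concerns the collapsed side of that diagram. For the spread-out strictly self-avoiding walk, in every dimension $d\ge2$, we prove collapse at every attraction above the mean-field $\theta$-point. The reward for a single contact is of order $L^{-d}$, so this is not a low-temperature regime.

### 1.1 Definition of the model

Fix $d\ge2$ and an integer $L\ge1$, and let $|\cdot|$ be the supremum norm. Sites $x,y\in\mathbb Z^d$ are *adjacent* if $0<|x-y|\le L$. Each site has $\Omega=(2L+1)^d-1$ neighbours. A *path* is a sequence of distinct sites in which consecutive sites are adjacent.

For a finite set $S$, let $e(S)$ be the number of adjacent pairs in $S$. Given $\gamma\ge0$ and $\nu\in\mathbb R$, set
$$
w(S)=(e^{-\nu}/\Omega)^{|S|}\,e^{\gamma e(S)/\Omega}. \tag{1.1}
$$
The weight of a path, or of a collection of paths and loops, is the weight of its vertex set. Counting consecutive vertices as contacts only shifts $\nu$.

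The *partition function* is
$$
c_n=\Omega^{-n}\sum_\omega e^{\gamma e(\omega)/\Omega},
$$
where the sum is over paths with $n$ vertices that start at $0$. Let $P_n$ be the corresponding probability measure. The *two-point function*, *susceptibility* and *correlation length of order $p$* are
$$
G_\nu(x)=\sum_{\omega:0\to x}w(\omega),\qquad \chi(\nu)=\sum_xG_\nu(x),\qquad \xi_p(\nu)^p=\frac1{\chi(\nu)}\sum_x|x|^pG_\nu(x).
$$

### 1.2 The critical point

The critical point is $\nu_c=\inf\{\nu:\chi(\nu)<\infty\}$. Flory–Huggins theory [9] approximates it by
$$
F=\sup_{0<\rho\le1}\Big(\frac{\gamma\rho}2-\frac{\psi(\rho)}\rho\Big),\qquad \psi(\rho)=\rho+(1-\rho)\log(1-\rho).
$$
Here $\psi(\rho)/\rho=\rho/2+\rho^2/6+\cdots$ has positive coefficients and infinite slope at $1$. Thus $F=0$ for $\gamma\le1$. For $\gamma>1$, the supremum is positive and is attained at a unique density $\phi\in(0,1)$, and
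$$
V(\rho):=\psi(\rho)-\tfrac12\gamma\rho^2+F\rho\ \ge\ \tfrac16\rho(\rho-\phi)^2,\qquad V(0)=V(\phi)=0. \tag{1.2}
$$
The predicted $\theta$-point is therefore $\gamma=1$.

### 1.3 The main result

**Theorem 1.1.** *Let $d\ge2$ and $\gamma>1$. There is $L_0=L_0(d,\gamma)$ such that, for every $L\ge L_0$, we have $|\nu_c-F|\le L^{-1/20}$ and the following hold with positive constants $c,C$ depending on $d,\gamma,L$.*

*(i) The critical two-point function obeys $G_{\nu_c}(x)\le Ce^{-c|x|}$. In particular, $\chi(\nu_c)$ and all $\xi_p(\nu_c)$ are finite.*

*(ii) For all $n\ge1$,*
$$
e^{-Cn^{(d-1)/d}}\le c_ne^{-\nu_cn}\le Ce^{-cn^{(d-1)/d}}.
$$

*(iii) For large $n$, with $P_n$-probability at least $1-2e^{-n^{1/d}}$,*
$$
n^{1/d}-1\le\operatorname{diam}\omega\le n^{1/d}(\log n)^C.
$$
*For $d=2$, the upper bound can be replaced by $C\sqrt n$.*

A mean-field approximation has an error proportional to the volume, so by itself it cannot detect a surface. We therefore use it only outside the globule and in a layer at its boundary. The interior is compared with the exact dense phase, about which we need to know very little. There are three ingredients.

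1. In Sections 2–3 we cut the polymer along a surface at a cost much smaller than the surface tension, and we bound the part outside the cut.
2. In Section 4 we use Shearer's entropy inequality to show that the dense phase fills a region of any shape with only a small boundary error. By gluing, this bounds the weight inside the cut.
3. In Sections 5–6 these bounds give a contour estimate. A continuity argument in $\nu$ then carries the dense phase to the critical point.

Section 7 completes the proof.

### 1.4 Critical exponents and polymer collapse

The size exponent $\bar\nu$ is predicted to drop from its self-avoiding walk value to $1/d$ at the $\theta$-point; see [1, 12, 14]. Theorem 1.1(iii) gives $\bar\nu=1/d$, with size measured by the diameter. The surface term in (ii) was predicted in [16]. Part (i) contrasts with the extended phase studied in [1], where the critical two-point function decays as a power and $\chi$ and $\xi_p$ diverge.

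Weak attraction has been treated in high dimensions by Ueltschi [20] and by Hammond and Helmuth [10]. For weakly self-avoiding walk, van der Hofstad and Klenke [11] proved localisation when the attraction exceeds the repulsion, and conjectured the rest of the phase diagram. Collapse is known for partially directed walks [4] and prudent walks [18], and condensation is known for walks without excluded volume [2, 3]. We know of no published proof of collapse for the unrestricted self-avoiding walk; see [5] for a survey.

Our coarse graining follows the contour method for Kac potentials [6, 13]. Merging polygons in a dense region is an idea used in [8]. The selection of droplets in Section 7.3 is a form of concentration-compactness [15].

The threshold $1$ is optimal in the following sense. Lemma 3.1 with $K=\varnothing$ holds for every $\gamma\ge0$, and gives $\limsup_n n^{-1}\log c_n\le F+o(1)$ as $L\to\infty$. For $\gamma\le1$ there is a matching lower bound, because the connective constant is $(1+o(1))\Omega$ [17]. By convexity in $\gamma$, the mean fraction of occupied neighbours of a monomer tends to $0$ for $\gamma<1$ and to $\phi$ for $\gamma>1$, when $n\to\infty$ and then $L\to\infty$.

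We do not prove the whole phase diagram. We obtain no exponent for $\gamma\le1$, and we do not identify an exact $\theta$-point at fixed $L$. The nearest-neighbour model is not covered. The logarithm in (iii) is presumably unnecessary.

## 2. Coarse graining

Until Section 7, constants $c,C$ depend only on $d$ and $\gamma>1$, and $L$ is large. We set
$$
\varepsilon=L^{-1/10},\qquad \eta=(\log L)^{-3d},\qquad M=\lceil(\log L)^{3d+5}\rceil,
$$
and assume throughout that $|\nu-F|\le\varepsilon^{1/2}$.

### 2.1 Cells

Partition the lattice into cubic *cells* of side $\lfloor\varepsilon L\rfloor$ and volume $v$. We work on $\mathbb Z^d$, or on a torus $\mathbb T$ of $T^d$ cells with $T$ large depending on $L$. For a set $K$ of cells, $|K|$ is the number of cells.

The cells form a lattice with the supremum distance, and *connected* refers to steps of distance $1$. There are at most $C^k$ connected sets of size $k$ containing a given cell.

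Let $R\asymp1/\varepsilon$ be the largest distance between two cells that contain adjacent sites. Cells are *linked* if their distance is at most $R$. They are *fully linked* if it is at most $R-2$, and then any two distinct sites in them are adjacent. Each cell is linked to $J=(2R+1)^d$ cells, including itself, and is fully linked to all but $O(\varepsilon J)$ of these. Also,
$$
Jv/\Omega=1+O(\varepsilon),\qquad J^3\le\varepsilon^2v. \tag{2.1}
$$

A *configuration* is a finite collection of vertex-disjoint oriented paths and oriented loops, with loops of length $2$ allowed. A *forest* has no loops. A *polygon* is a single loop of length at least $3$. Every path has two *ends*, its first and last vertices, which may coincide.

### 2.2 Closing of paths

**Lemma 2.1.** *Fix a cell $\alpha_0$ and a family of configurations. Suppose that each member $\sigma$ is given a finite connected set $\Gamma(\sigma)\ni\alpha_0$ of cells that contains all its ends and a vertex of each of its loops. Let $q(\sigma)$ be the number of its paths and loops, plus $J|\Gamma(\sigma)|$.*

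*There is a map $\sigma\mapsto\pi(\sigma)$ into polygons such that $\pi(\sigma)$ passes within distance $L$ of $\alpha_0$, the number of vertices changes by at most $Cq(\sigma)$, and*
$$
\sum_{\sigma:\,\pi(\sigma)=\pi}w(\sigma)L^{-Cq(\sigma)}\le w(\pi)\quad\text{for every polygon }\pi.
$$

*Proof.* Let $\Gamma^+$ consist of the cells linked to $\Gamma$. Open each loop at a vertex in $\Gamma$, so that all ends lie in $\Gamma^+$. While some cell contains three ends, join two of them that belong to different paths. Paths are reoriented as needed.

Next we make two sites vacant in each cell of $\Gamma^+$. A cell with fewer than two vacant sites contains more than $2J^2$ interior vertices of paths. Hence it contains two non-consecutive ones, $x$ and $y$, whose predecessors $x^-,y^-$ lie in one cell and whose successors $x^+,y^+$ lie in one cell. Delete $x,y$ and add the bonds $x^-y^-$ and $x^+y^+$. Whether or not $x,y$ lie on the same path, this creates no loop and preserves the ends.

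Form a multigraph on $\Gamma^+$ with one edge for each path, joining the cells of its ends. Add each edge of a rooted spanning tree of $\Gamma^+$ once or twice, so that all degrees become even. Take an Euler tour. Replace each copy of a tree edge by a new one-vertex path in the cell farther from the root. Consecutive paths in the tour then have ends in cells at distance at most $2$, and we join them. The result is a polygon.

At most $Cq$ vertices and bonds have changed, all within distance $2R$ of $\Gamma$. The weight changes by a factor at most $L^{Cq}$. Given $\pi$ and $q$, there are at most $C^q$ choices of $\Gamma$. Since $|\Gamma|\le q$, there are at most $L^{Cq}$ choices for the changes and the original orientations. Summing over $q$ proves the lemma. ∎

**Lemma 2.2.** *Suppose that some ends of a forest are arranged in $k$ groups. Each group has equally many last and first vertices, at most $v$ of each, and these are joined by a bijection. At least half of the choices of bijections create at most $2k(1+\log v)$ loops.*

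*Proof.* Join the last vertices one at a time, uniformly at random. When $i$ choices remain in a group, at most one closes a loop. The mean number of loops is therefore at most $k(1+\log v)$. ∎

### 2.3 Local densities and boundary data

For a configuration, let $\ell_\alpha=v\rho_\alpha$ be the number of vertices in the cell $\alpha$. Let $m_{\alpha\beta}$ be the number of bonds from $\alpha$ to $\beta$. Define
$$
g_\alpha=\frac1v\sum_{\beta\text{ linked to }\alpha}\Big|m_{\alpha\beta}-\frac{\ell_\alpha}J\Big|,\qquad \delta_\alpha=|\rho_\alpha-\phi|+g_\alpha\le3.
$$
The *energy* of a set $O$ of cells is
$$
\mathcal E(O)=v\sum_{\alpha\in O}V(\rho_\alpha)+\frac{\gamma v}{4J}\sum_{\alpha,\beta\in O\text{ linked}}(\rho_\alpha-\rho_\beta)^2.
$$

For a finite set $K$ of cells, let $\partial K$ consist of the cells, inside or outside $K$, that are linked to a cell on the other side. Set
$$
a_K=v\sum_{\alpha\in\partial K}(\delta_\alpha+\varepsilon).
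$$
A *port* is an ordered pair $(\alpha,\beta)$ of fully linked cells, exactly one of which lies in $K$. It is *incoming* if $\beta\in K$ and *outgoing* otherwise. There are $P_K$ ports of each kind. The equilibrium number of bonds through a port is $\bar m=\lfloor\phi v/J\rfloor$.

A *$K$-system* $\sigma$ is a forest in $K$ together with attachments of ends to ports. A first vertex in $\beta$ may be attached to an incoming port $(\alpha,\beta)$. A last vertex in $\alpha$ may be attached to an outgoing port $(\alpha,\beta)$. Each port has at most $\bar m$ attachments, and the other ends are *loose*. With distances measured in cells, define
$$
\Delta(\sigma)=\sum_{\text{ports}}(\bar m-\#\text{attachments})+\sum_{\text{loose ends }x}\big(1+J\operatorname{dist}(x,\partial K)\big)+v\sum_{\alpha\in K\cap\partial K}|\rho_\alpha-\phi|,
$$
$$
\kappa(K)=(\bar m!)^{P_K}\exp\Big(\frac{\gamma\phi^2vP_K}{2J}\Big),\qquad Y(K)=\kappa(K)\sum_\sigma w(\sigma)L^{-A\Delta(\sigma)}. \tag{2.2}
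$$
The constant $A$ is fixed in Lemma 4.2. The factor $\kappa(K)$ gives $K$ half of the entropy and energy of the connections across its boundary.

A forest or polygon $\omega$ has a *restriction* $\sigma_K(\omega)$. We keep its vertices and bonds in $K$. At each port we attach the ends of the lexicographically first $\min(\bar m,m_{\alpha\beta})$ crossing bonds. If $\omega$ is a polygon contained in $K$, we delete one bond by a fixed rule. Call an end of $\sigma_K(\omega)$ *original* if it does not come from a crossing bond.

We have $\sum_\beta|m_{\alpha\beta}-\bar m|\le v\delta_\alpha+J$, and only a fraction $O(\varepsilon)$ of links are not full. Hence at most $Ca_K$ crossing bonds are left unattached, and
$$
\Delta(\sigma_K(\omega))\le Ca_K+\sum_{\text{original ends }x}\big(1+J\operatorname{dist}(x,\partial K)\big). \tag{2.3}
$$
Similarly, the number $e_\times$ of adjacent pairs of vertices on opposite sides of the boundary of $K$ satisfies
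$$
\Big|\frac{e_\times}\Omega-\frac{\phi^2vP_K}J\Big|\le Cv\sum_{\alpha\in\partial K}(|\rho_\alpha-\phi|+\varepsilon). \tag{2.4}
$$

## 3. Mean-field approximation

The following lemma bounds the part of a forest outside $K$. It includes the case $K=\varnothing$, where $\kappa=1$ and $a_K=0$.

**Lemma 3.1.** *There is a constant $C_1$ with the following property. Let $O=K^c$, let $\mathcal A\subset O$ be finite, and let $\lambda\in[0,1]$. Put $h=F-\nu+C_1\varepsilon$. For each $K$-system $\sigma$ and each finite set $X$ of sites,*
$$
\sum_\omega w(\omega)\exp\Big(\mathcal E(O)-hn_O+\lambda v\sum_{\alpha\in\mathcal A}g_\alpha-C_1a_K\log L\Big)\le\kappa(K)w(\sigma)L^{C_1|X|}e^{(\lambda^2v+J)|\mathcal A|}.
$$
*The sum is over forests with restriction $\sigma$ whose set of first vertices is $X$, and $n_O$ is the number of vertices in $O$.*

*Proof.* The part of $\omega$ in $O$ consists of arcs. We reconstruct $\omega$ from $\sigma$ in four stages.

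First, at each loose last vertex of $\sigma$, decide whether the path stops or, if not, which cell it enters. There are $J+1$ options at each of at most $Ca_K+2|X|$ ends. The initial cells of all arcs are now known.

Second, choose the sequence of cells visited by each arc, including the cell of $K$ that it finally enters, if any. Consider independent walks on cells, started at the initial cells. At each step a walk is killed with probability $\varepsilon$, and otherwise jumps to a uniformly chosen linked cell. It stops on entering $K$. The given sequences have probability at least
$$
\varepsilon^{|X|}\big((1-\varepsilon)/J\big)^{n_O}.
$$
They determine $\rho_\alpha$ and $g_\alpha$ for $\alpha\in O$.

Third, choose the sites within the cells. Comparison with the integral of $\log(1-\rho)$ bounds the number of choices by
$$
\prod_{\alpha\in O}v(v-1)\cdots(v-\ell_\alpha+1)\le v^{n_O}\exp\Big(-v\sum_{\alpha\in O}\psi(\rho_\alpha)+\varepsilon n_O\Big).
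$$

Fourth, join the arcs that enter $K$ to first vertices of $\sigma$. Each incoming port gives at most $\bar m!$ choices, apart from a factor $v^2$ for each unattached bond. This stage has at most $(\bar m!)^{P_K}L^{Ca_K}$ choices.

By (2.1), the contacts within $O$ contribute to $\log w(\omega)$ at most $C\varepsilon n_O$ plus
$$
\frac{\gamma v}{2J}\sum_{\alpha,\beta\in O}\rho_\alpha\rho_\beta=\frac{\gamma v}2\sum_{\alpha\in O}\rho_\alpha^2-\frac{\gamma v}{4J}\sum_{\alpha,\beta\in O}(\rho_\alpha-\rho_\beta)^2-\frac{\gamma v}{2J}\sum_{\alpha\in O,\,\beta\in K}\rho_\alpha^2,
$$
where the double sums are over linked pairs. By (2.4), the last term and the contacts across the boundary together contribute $\gamma\phi^2vP_K/(2J)+O(a_K)$.

We multiply these estimates and use (1.2) and (2.1). It remains to bound the expectation of $\exp(\lambda v\sum_{\mathcal A}g_\alpha)$ for the cell walks, on the event that each cell of $\mathcal A$ is visited at most $v$ times.

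Expand the absolute values in $g_\alpha$, using at most $2^{J|\mathcal A|}$ choices of signs. For fixed signs, $v\sum_{\mathcal A}g_\alpha$ becomes a sum over the jumps from $\mathcal A$ of conditionally centred variables with range at most $2$. There is an error of at most $|X|$ from the killed walks. By Hoeffding's lemma, each jump contributes at most $e^{\lambda^2/2}$ to the exponential moment. There are at most $v|\mathcal A|$ such jumps, and the lemma follows. ∎

## 4. The dense phase in finite volume

Let $Z=Z(\nu)$ be the total weight of the polygons on $\mathbb T$. Let $E$ denote expectation for the corresponding random polygon, whose law is invariant under translations of the cells. Define
$$
p=|\mathbb T|^{-1}\log Z,\qquad u=E\,\delta_0,\qquad \nu_\pm=F\pm\varepsilon^{1/2}.
$$

### 4.1 Initial estimates

**Lemma 4.1.** *There is $\nu_{\mathbb T}\in(\nu_-,\nu_+)$ with $\log Z(\nu_{\mathbb T})=|\mathbb T|^{1/2}$. For $\nu\in[\nu_-,\nu_{\mathbb T}]$,*
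$$
EV(\rho_0)\le C\varepsilon^{1/2},\qquad Eg_0\le C\varepsilon^{1/4}. \tag{4.1}
$$
*Moreover, $u(\nu_-)\le C\varepsilon^{1/4}$.*

*Proof.* Let $J'$ be the number of other cells fully linked to a given cell, and let $\ell=J'\bar m=(\phi+O(\varepsilon))v$. Choose $\ell$ sites in each cell. Assign to each a predecessor cell and a successor cell, using each of the $J'$ cells $\bar m$ times for each purpose. Then join the sites by bijections.

The number of choices per cell is
$$
\binom v\ell\frac{(\ell!)^2}{(\bar m!)^{J'}}=\exp\big(\ell\log(vJ)-v\psi(\phi)+O(\varepsilon v)\big).
$$
Each resulting configuration has $e(S)/\Omega\ge(\phi^2/2-C\varepsilon)v|\mathbb T|$. Lemma 2.2, and Lemma 2.1 with $\Gamma=\mathbb T$, turn half of these configurations into polygons at cost $\exp(CJ|\mathbb T|\log^2L)$. Since $V(\phi)=0$,
$$
p\ge v\big(\phi(F-\nu)-C\varepsilon\big). \tag{4.2}
$$

Now open each polygon at a vertex and apply Lemma 3.1 with $K=\varnothing$. With $\mathcal A=\varnothing$, this gives $Z(\nu_+)\le L^C|\mathbb T|$. Together with (4.2), it proves the existence of $\nu_{\mathbb T}$. With $\mathcal A=\mathbb T$ and $\lambda=\varepsilon^{1/4}$, Jensen's inequality and $Z\ge1$ give (4.1).

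Finally, at $\nu=\nu_-$, Jensen's inequality with $\mathcal A=\varnothing$ gives
$$
p\le hvE\rho_0+|\mathbb T|^{-1}\log(L^C|\mathbb T|).
$$
Comparison with (4.2) shows that $E\rho_0\ge\phi-C\varepsilon^{1/2}$. By (1.2) and (4.1), $E(\rho_0-\phi)_+\le C\varepsilon^{1/4}$. These bounds and (4.1) give the last assertion. ∎

### 4.2 Gluing and entropy

In this subsection, $K$ is a nonempty proper subset of $\mathbb T$, and $\Gamma$ is a connected set of cells containing $\partial K$.

**Lemma 4.2.** *If the constant $A$ in (2.2) is large enough, then*
$$
Y(K)Y(K^c)\le Z\exp\big(C(\varepsilon v|\partial K|+J|\Gamma|)\log L\big).
$$

*Proof.* Take a $K$-system $\sigma$ and a $K^c$-system $\sigma'$, and put $\Delta=\Delta(\sigma)+\Delta(\sigma')$. At each port, join as many attached ends as possible, leaving out the lexicographically last ones on the larger side. There are at least $(\bar m!)^{2P_K}v^{-\Delta}$ ways to do this.

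By Lemma 2.2, at least half of them give a configuration $\zeta$ with at most $CJ|\partial K|\log L$ loops. It has at most $C\Delta$ paths, and all its loops meet $\partial K$. By (2.4),
$$
w(\zeta)\ge w(\sigma)w(\sigma')\exp\big(\gamma\phi^2vP_K/J-C\Delta-C\varepsilon v|\partial K|\big).
$$

Enlarge $\Gamma$ by a shortest route from each end of $\zeta$ to $\partial K$. Then
$$
q(\zeta)\le C\big(\Delta+J|\Gamma|+J|\partial K|\log L\big).
$$
The pair $(\sigma,\sigma')$ is determined by $\zeta$ and the former attachments of its ends, for which there are at most $L^{Cq(\zeta)}$ choices. Apply Lemma 2.1. The factors $(\bar m!)^{2P_K}$ and $\exp(\gamma\phi^2vP_K/J)$ multiply to $\kappa(K)\kappa(K^c)$, and the losses $L^{C\Delta}$ are absorbed by taking $A$ large. ∎

Let $H$ denote Shannon entropy. We use Shearer's inequality [7] in the following form. If each member of a finite family $\mathcal X$ of discrete random variables belongs to exactly $k$ of the subfamilies $\mathcal X_1,\dots,\mathcal X_N$, then $kH(\mathcal X)\le\sum_iH(\mathcal X_i)$.

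Write $\operatorname{depth}(K)=\max_{\alpha\in K}\operatorname{dist}(\alpha,\partial K)$.

**Lemma 4.3.** *For $t\ge0$, with $p$ and $u$ evaluated at $\nu$,*
$$
\log Y_{\nu-t}(K)\ge p|K|+t(\phi-u)v|K|-C\big((u+\varepsilon)v|\partial K|+J\operatorname{depth}(K)\big)\log L.
$$
*This remains true if the sum defining $Y$ is restricted to systems with at most two ends outside $\partial K$.*

*Proof.* Encode the random polygon $\pi$ by two kinds of variables. The variable of a cell records its occupied sites, together with the cells of their predecessors and successors. The variable of an ordered linked pair $(\alpha,\beta)$ records the permutation of $m_{\alpha\beta}$ elements that matches the tails of the bonds from $\alpha$ to $\beta$ with their heads, both listed lexicographically.

Let $\mathcal X^-$ consist of the variables of cells and pairs contained in $K$. Let $\mathcal X^+$ also include the pairs with exactly one cell in $K$. The translates of these two families cover each variable exactly $2|K|$ times. Hence
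$$
H(\mathcal X^-)+H(\mathcal X^+)\ge2\frac{|K|}{|\mathbb T|}H(\pi).
$$
Given $\mathcal X^-$, the sizes of the additional permutations are known, so
$$
H(\mathcal X^+)\le H(\mathcal X^-)+2P_K\log\bar m!+C(Ea_K)\log L.
$$
The restriction $\sigma=\sigma_K(\pi)$ determines $\mathcal X^-$, apart from one cell for each loose end. Therefore
$$
H(\sigma)\ge\frac{|K|}{|\mathbb T|}H(\pi)-P_K\log\bar m!-C(Ea_K)\log L.
$$
By translation invariance and (2.4),
$$
E\log w(\sigma)=\frac{|K|}{|\mathbb T|}E\log w(\pi)-\frac{\gamma Ee_\times}{2\Omega}\ge\frac{|K|}{|\mathbb T|}E\log w(\pi)-\frac{\gamma\phi^2vP_K}{2J}-CEa_K.
$$

Now $H(\pi)+E\log w(\pi)=p|\mathbb T|$ and $Ea_K=(u+\varepsilon)v|\partial K|$. The mean number of vertices of $\sigma$ is at least $(\phi-u)v|K|$. Also, $\sigma$ has at most two original ends, so (2.3) bounds $E\Delta(\sigma)$. The result follows from the Gibbs variational inequality for the sum in (2.2), with the law of $\sigma$ as trial distribution. ∎

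**Proposition 4.4.** *If $u\le4\eta$, then*
$$
\log Y(K)\le p|K|+C\big(\eta v|\partial K|+J|\Gamma|\big)\log L. \tag{4.3}
$$

*Proof.* If $\operatorname{depth}(K^c)\le10|\Gamma|$, combine Lemma 4.2 with Lemma 4.3 for $K^c$ and $t=0$.

Otherwise $T>10|\Gamma|$, and $\Gamma$ lies in a cube of side $|\Gamma|$. The complement of this cube is connected and avoids $\partial K$, and the depth assumption forces it to lie in $K^c$. So $K$ lies in the cube.

Let $\tilde K$ be a union of $N\asymp(T/|\Gamma|)^d$ translates of $K$, arranged in an array with spacings between $4|\Gamma|$ and $8|\Gamma|$. Then $Y(\tilde K)=Y(K)^N$ and $\operatorname{depth}(\tilde K^c)\le C|\Gamma|$. Also, $\partial\tilde K$ lies in a connected set of at most $CN|\Gamma|$ cells. Apply the two lemmas to $\tilde K$ and its complement, and divide by $N$. ∎

## 5. The contour estimate

### 5.1 Blocks and collars

Put $k_0=\lfloor R/4\rfloor$ and $b=8Mk_0$. A *block* is a cube of $b^d$ cells, and from now on $T$ is a multiple of $b$. Adjacency, distance and connectedness of blocks are defined as for cells.

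A cell is *thin* if $\rho_\alpha<\phi/2$, and *dense* otherwise. A block is *bad* if more than a fraction $\eta$ of its cells are thin, and *good* otherwise. The surface tension per block will be of order at least
$$
\tau=\eta^{(d-1)/d}\,vb^d/M.
$$

Let $\mathcal O$ be a connected component of the bad blocks. On $\mathbb Z^d$ we always take the infinite one. The components of its complement are called *cores*. The *collar* $\mathcal C$ is the set of blocks outside $\mathcal O$ that are adjacent to it; these blocks are good. The *contour* $\mathcal G$ is the union of $\mathcal C$ and the occupied blocks of $\mathcal O$.

**Lemma 5.1.** *The part $\mathcal C_i$ of the collar in any one core lies in a connected set of at most $C|\mathcal C_i|$ blocks. On $\mathbb Z^d$ it is itself connected.*

*Proof.* We use the argument of [19]. Both the core and its complement are connected. Consider the edges between them in the adjacency graph of blocks. Divide these edges into classes by relating two that lie in a common triangle. Each class meets every triangle in an even number of edges, and its endpoints in the core form a connected set.

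Triangles generate the cycles of the graph on $\mathbb Z^d$. Therefore a class on $\mathbb Z^d$, or a class that fits in a cube of less than half the side of the torus, is the edge boundary of some set. Since the core and its complement are connected, such a class is the whole boundary.

In the remaining case, every class involves at least $cT/b$ blocks. The classes can then be joined by routes of length at most $T/b$ each. ∎

**Lemma 5.2.** *Let $\omega$ be a forest whose set of first vertices is $X$. Let $O$ be a set of cells contained in $\mathcal O\cup\mathcal C$ that includes all cells within $b/8$ cells of $\mathcal O$. Then*
$$
\mathcal E(O)\ge c\tau|\mathcal C|,\qquad \mathcal E(O)\ge c\,\frac\eta M\,n_O,\qquad \mathcal E(O)\ge cM(|\mathcal G|-C|X|). \tag{5.1}
$$

*Proof.* Let $Q$ be a box tiled by cubes of $k_0^d$ cells, with side lengths between $b$ and $2b$. Let $f$ be its fraction of thin cells, and put $f_*=\min(f,1-f)$. We claim that
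$$
\mathcal E(Q)\ge cvb^d\min\big(f_*,\,f_*^{(d-1)/d}/M\big). \tag{5.2}
$$

If $\alpha$ is thin and $\beta$ is dense, then $V(\rho_\alpha)+(\rho_\alpha-\rho_\beta)^2\ge c$. So $\mathcal E(Q)$ is at least $cv/J$ times the number of linked thin–dense pairs. Cells in the same or adjacent small cubes are linked. Let $f_i$ be the thin fraction in the $i$th small cube, and let $I=\{i:f_i\ge1/2\}$. Then
$$
\mathcal E(Q)\ge cvk_0^d\Big(\sum_i\min(f_i,1-f_i)+|\partial I|\Big),
$$
where $\partial I$ is the edge boundary of $I$ within $Q$. Let $N\asymp M^d$ be the number of small cubes. Either the sum is at least $f_*N/2$, or both $I$ and its complement have at least $f_*N/2$ elements. In the latter case the isoperimetric inequality in a box gives $|\partial I|\ge c(f_*N)^{(d-1)/d}$. This proves (5.2).

Within distance $1$ of each collar block there are a block of $\mathcal O$ and a good block that share a face. Apply (5.2) to the bad block together with the adjoining slab of thickness $b/8$. This box lies in $O$ and has $f_*\ge\eta/2$, so its energy is at least $c\tau$. These boxes have bounded overlap, which proves the first inequality.

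By (1.2), each vertex in a thin cell of $O$ contributes at least $c$ to the energy. A bad block has $f_*\ge\eta(1-f)$, so by (5.2) it has energy at least $c\eta v/M$ per dense cell. The first inequality provides the same amount for each collar cell. This proves the second inequality.

For the third, consider an occupied block of $\mathcal O$. If it is within distance $1$ of a collar block or of a block with a dense cell, the preceding estimates assign it energy at least $cM$. At most $C|X|$ blocks are within distance $1$ of a block that meets $X$. In every other case, a path followed backwards from the block visits at least $M$ vertices in thin cells of that block and its neighbours. ∎

### 5.2 The weight of a contour

**Proposition 5.3.** *Suppose that (4.3) holds on $\mathbb T$ with $p\ge0$, or for finite sets in $\mathbb Z^d$ with $p=0$. Fix $\mathcal O$, $\mathcal G$ and $X$. Consider the forests with these data whose ends lie in blocks within distance $2$ of $\mathcal O$. On $\mathbb Z^d$, two ends may be exceptions.*

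*The total weight of these forests is at most*
$$
\exp\big(pb^d|\mathcal O^c|-c\tau|\mathcal C|-cM|\mathcal G|+CJb|X|\log L\big), \tag{5.3}
$$
*where the sizes of $\mathcal O^c,\mathcal C,\mathcal G$ are counted in blocks.*

*Proof.* If $\mathcal C=\varnothing$, use Lemma 3.1 with $K=\varnothing$ and Lemma 5.2. Assume now that $\mathcal C\neq\varnothing$.

We first choose where to cut. For $i\ge1$, put $t_i=b/8+(2R+1)i$. Let $K^i$ be the set of cells at distance more than $t_i$ from $\mathcal O$. At least $cM$ values of $i$ have $t_i\le b/3$, and we consider only these. The sets $\partial K^i$ are disjoint and lie in the collar.

Put $a_i=a_{K^i}$ and $a_0=\varepsilon vb^d|\mathcal C|$. Some $i$ satisfies
$$
a_i\le\frac{C\log L}M\sum_{0\le i'<i}a_{i'}. \tag{5.4}
$$
Indeed, otherwise the partial sums would grow geometrically to more than $La_0$, whereas their total is at most $Cvb^d|\mathcal C|$. At the cost of a factor $M$, we fix such an $i$.

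Write $K=K^i$ and $O=K^c$, and let $\mathcal A$ be the set of collar cells in $O$. By (1.2),
$$
\delta_\alpha\le\mathbf 1_{\alpha\text{ thin}}+\eta+CV(\rho_\alpha)/\eta+g_\alpha.
$$
Collar blocks are good, so (5.4) gives
$$
a_K\le\frac{C\log L}M\Big(\eta vb^d|\mathcal C|+\frac{\mathcal E(O)}\eta+v\sum_{\alpha\in\mathcal A}g_\alpha\Big). \tag{5.5}
$$
On $\mathbb Z^d$, every point of a core is within $b|\mathcal C|$ cells of the collar. Thus (2.3) and the assumption on the ends give
$$
\Delta(\sigma_K(\omega))\le Ca_K+CJb(|X|+|\mathcal C|).
$$

Take $\lambda=C'(\log L)^2/M$, with $C'$ large enough that (5.5) yields
$$
\big(C_1a_K+A\Delta(\sigma_K(\omega))\big)\log L\le\lambda\eta vb^d|\mathcal C|+\frac\lambda\eta\mathcal E(O)+\lambda v\sum_{\mathcal A}g_\alpha+CJb(|X|+|\mathcal C|)\log L.
$$
The definitions of $\eta$ and $M$ imply that, as $L\to\infty$,
$$
\lambda/\eta\to0,\qquad hM/\eta\to0,\qquad \big(\lambda\eta v+\lambda^2v+J\log L\big)b^d=o(\tau).
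$$
In particular, (5.1) gives $hn_O+\lambda\mathcal E(O)/\eta\le\mathcal E(O)/2$. Insert these bounds in Lemma 3.1, sum over $\sigma$, and use (5.1) for the remaining half of the energy. The total weight is at most
$$
M\,Y(K)\exp\big(-c\tau|\mathcal C|-cM|\mathcal G|+CJb|X|\log L\big).
$$

Finally, $Y(K)$ factorises over the cores. Apply (4.3) in each core, with $\Gamma$ supplied by Lemma 5.1. Since $|\partial K|\le Cb^d|\mathcal C|/M$, this gives
$$
\log Y(K)\le pb^d|\mathcal O^c|+C\big(\eta v/M+J\big)b^d|\mathcal C|\log L=pb^d|\mathcal O^c|+o(\tau)|\mathcal C|.
$$
The error and the factor $M$ are absorbed by decreasing $c$. ∎

## 6. Existence of the critical parameter

**Proposition 6.1.** *For large $T$, we have $u\le3\eta$ throughout $[\nu_-,\nu_{\mathbb T}]$.*

*Proof.* The function $u$ is continuous in $\nu$, and $u(\nu_-)\le3\eta$ by Lemma 4.1. It suffices to show that $u\le4\eta$ implies $u\le3\eta$. Under this assumption, Propositions 4.4 and 5.3 apply, with $p\ge|\mathbb T|^{-1/2}$.

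Suppose that the block at the origin is bad, and let $\mathcal O$ be its component. Open the polygon at a vertex in the collar, or anywhere if the collar is empty. Dividing (5.3) by $Z=e^{p|\mathbb T|}$ bounds the probability of given $\mathcal O,\mathcal G,X$ by
$$
\exp\big(-pb^d|\mathcal O|-c\tau|\mathcal C|-cM|\mathcal G|+CJb\log L\big).
$$

The polygon is connected and visits every collar block. By Lemma 5.1, $\mathcal G$ therefore lies in a connected set of at most $Ck$ blocks, where $k=|\mathcal G|$. Either this set is within distance $Ck$ of the origin, or $\mathcal O$ contains at least half of the torus. To see this, enclose the set in a cube of side $Ck$, whose complement is either contained in $\mathcal O$ or disjoint from it.

The collar determines $\mathcal O$. Hence the terms with $\mathcal C\ne\varnothing$ and $\mathcal G$ near the origin sum to at most
$$
\sum_{k\ge1}C^kvb^d\,e^{-c\tau/2-cMk}\le\eta/2.
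$$
All other terms have $pb^d|\mathcal O|\ge|\mathbb T|^{1/2}/2$. They have at most a factor $|\mathbb T|$ of additional choices, so their sum tends to zero as $T\to\infty$.

A block is thus bad with probability at most $\eta$, and a cell is thin with probability at most $2\eta$. Since $|\rho_0-\phi|\le\mathbf 1_{0\text{ thin}}+C\sqrt{V(\rho_0)}$, it follows from (4.1) that $u\le2\eta+C\varepsilon^{1/4}\le3\eta$. ∎

Let $\nu_*\in[\nu_-,\nu_+]$ be a limit point of $\nu_{\mathbb T}$ as $T\to\infty$. For a fixed finite $K$, the quantity $Y(K)$ is continuous in $\nu$ and does not depend on the large torus in which $K$ is placed. Also, $p(\nu_{\mathbb T})\to0$.

Consequently, at $\nu=\nu_*$, both (4.3) and Lemma 4.3 hold on $\mathbb Z^d$, with $p=0$ and with $u$ replaced by $3\eta$.

## 7. Conclusion of the argument

We now fix $L$, set $\nu=\nu_*$, and allow constants to depend on $L$.

### 7.1 The surface of the polymer

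The *exterior* of a forest is the infinite connected component of its empty blocks. Let $U(\omega)$ be the complement of the exterior. A block of $U$ is *exposed* if it is adjacent to the exterior, and $s(\omega)$ is the number of exposed blocks. Exposed blocks are occupied and belong to the contour $\mathcal G$.

**Lemma 7.1.** *Let $\Sigma$ be a finite set of blocks. Consider forests whose first vertices lie in $\Sigma$ and whose ends, with at most two exceptions, lie within two blocks of the exterior. The sum over these forests satisfies*
$$
\sum_\omega w(\omega)e^{s(\omega)}\le e^{C|\Sigma|}.
$$

*Proof.* There are at most $e^{C|\Sigma|}$ choices of $X$, and $|X|\le C|\Sigma|$. Follow a path backwards from any block of $\mathcal G$, using Lemma 5.1 whenever it crosses a core. This shows that each component of $\mathcal G$ either meets $\Sigma$ or surrounds a block of $\Sigma$. A component with $k$ blocks therefore has at most $C_d^k|\Sigma|$ possible choices, including the choice of its collar blocks, where $C_d$ depends only on $d$. Sum (5.3), using $s\le|\mathcal G|$ and the fact that $M$ is large. ∎

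For a path with $n$ vertices, the isoperimetric inequality gives $s(\omega)\ge cn^{(d-1)/d}$. Every coordinate slice of blocks that meets $U$ contains an exposed block, so also $s(\omega)\ge c\operatorname{diam}\omega$. Lemma 7.1, with $\Sigma$ the block of the origin, gives
$$
G_{\nu_*}(x)\le Ce^{-c|x|},\qquad c_ne^{-\nu_*n}\le Ce^{-cn^{(d-1)/d}}. \tag{7.1}
$$

### 7.2 Lower bound on the partition function

**Lemma 7.2.** *For each $m\ge1$, there is a family of forests in a cube of side $Cm^{1/d}$ with total weight at least $\exp(-Cm^{(d-1)/d})$. Each member has between $m-Cm^{(d-1)/d}$ and $m$ vertices. Its ends lie in a connected set of at most $Cm^{(d-1)/d}$ cells that contains a fixed corner of the cube.*

*Proof.* Let $K$ be a cube of $k^d$ blocks. Let $\mathfrak F$ be the family of forests in $K$ with all but at most two ends in $\partial K$. Forgetting the attachments and the factor $\kappa(K)$ changes weights by $e^{O(k^{d-1})}$. Hence Lemmas 4.3 and 7.1 give
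$$
\sum_{\mathfrak F}w(\omega)e^{t|\omega|}\ge e^{ctk^d-Ck^{d-1}},\qquad \sum_{\mathfrak F}w(\omega)\le e^{Ck^{d-1}},
$$
where $|\omega|$ is the number of vertices. Take $t$ to be a large constant divided by $k$. Since $|\omega|\le Ck^d$, the members with at least $ck^d/2$ vertices have total weight at least $e^{-Ck^{d-1}}$. Choose $k\asymp m^{1/d}$ with $ck^d/2\ge m$.

Cut each such forest along the last hyperplane between layers of blocks that leaves at most $m$ vertices on its left. The bonds and contacts across the cut cost at most $e^{Ck^{d-1}}$. By Lemma 7.1, the possible right parts have total weight at most $e^{Ck^{d-1}}$. So, for one of the hyperplanes, the left parts form the required family. The connected set consists of the boundary blocks of the left box and routes to the two exceptional ends. ∎

**Lemma 7.3.** *Let $\mathfrak F$ be a family of forests in $\{x_1<0\}$, each with $n-m$ vertices. Suppose that the ends of each lie in a connected set of at most $q$ cells containing the cell of the origin. If $m/q$ exceeds a large constant, then*
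$$
\sum_{\mathfrak F}w\le n^C\exp\big(C(q+m^{(d-1)/d})\big)\,c_ne^{-\nu_*n}.
$$

*Proof.* Put $q'=q+m^{(d-1)/d}$. Apply Lemma 7.2 with $\lfloor m-C'q'\rfloor$ in place of $m$, placing the cube in $\{x_1\ge0\}$ with its corner at the origin. The union of one of these forests with a member of $\mathfrak F$ has weight at least the product of their weights.

Close the union using Lemma 2.1, at cost $e^{Cq'}$. If $C'$ is large, the polygon has $n'$ vertices with $0\le n-n'\le Cq'$. Delete the bond leaving its lexicographically largest vertex, and continue from that vertex with $n-n'$ unit steps in the first coordinate direction. This costs another factor $e^{Cq'}$.

Finally, translate the path so that it starts at $0$. The polygon passes within bounded distance of the origin, so at most $n^C$ polygons give the same path. ∎

Apply Lemma 7.3 to the family containing only the empty forest, with $m=n$ and $q=1$. This gives
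$$
c_ne^{-\nu_*n}\ge e^{-Cn^{(d-1)/d}} \tag{7.2}
$$
for large $n$, and hence for all $n$ after increasing $C$. By (7.1) and (7.2), $\nu_*=\nu_c$. This proves Theorem 1.1(i)–(ii) and the estimate for $\nu_c$.

### 7.3 The diameter

The lower bound in (iii) follows from self-avoidance. By Lemma 7.1 and (7.2),
$$
P_n\big(s(\omega)>Cn^{(d-1)/d}\big)\le e^{-n^{(d-1)/d}}. \tag{7.3}
$$
For $d=2$, this completes the proof. For $d\ge3$, we must still exclude long protrusions and distant droplets. By (7.3) and the isoperimetric inequality, we may assume that $|U|\le Cn$. Distances below are measured in blocks.

*Selection of droplets.* Let $D=\lceil n^{1/d}\log^3n\rceil$, and let $\Lambda$ be a large constant. For a finite set $\mathcal X$ of blocks, let $N_t$ be its $t$-neighbourhood. Define
$$
u_t=|U\setminus N_t|,\qquad \Sigma_t=U\cap(N_{t+1}\setminus N_{t-1}),
$$
and let $s_t$ be the number of exposed blocks outside $N_t$. Start with $\mathcal X$ equal to the block of the origin and $t=D$. Repeat the following two steps.

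1. The function $\log(1+u_t)+\log(1+s_t)$ is non-increasing and at most $C\log n$. Increase $t$ by at most $D$ so that its decrease from $t-1$ to $t+1$ is at most $C(\log n)/D$. If $u_t=0$, stop. Otherwise,
$$
|\Sigma_t|\le Cu_t^{(d-1)/d}/\log^2n, \tag{7.4}
$$
and $\Sigma_t$ contains at most $C(1+s_t)(\log n)/D$ exposed blocks.

2. If $s_t\ge\Lambda u_t^{(d-1)/d}$, stop. Otherwise $U\setminus N_t$ has at most $2\Lambda u_t^{(d-1)/d}$ boundary blocks. Tile the lattice by cubes $Q$ of side $D$, each of which is less than half filled by $U$. The isoperimetric inequality in these cubes gives
$$
\sum_Q|Q\cap U\setminus N_t|^{(d-1)/d}\le C\Lambda u_t^{(d-1)/d}.
$$
Hence one cube contains at least $c\Lambda^{-d}u_t$ blocks of $U\setminus N_t$. Add its centre to $\mathcal X$.

Each round reduces $u_t$ by a constant factor. The procedure therefore ends with $|\mathcal X|\le C\log n$ and $t\le CD\log n$. Each component of $N_t$ has diameter at most $D'=CD\log^2n$.

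Suppose that $\operatorname{diam}\omega>D(\log n)^{C_2}$, where $C_2$ is large. The set $N_t$ meets at most $CD\log^2n$ slices in each coordinate direction. Hence
$$
s:=s_t\ge D(\log n)^{C_2-1},
$$
and the procedure stopped in Step 2. Put $\Sigma=\Sigma_t$, and let $m$ be the number of vertices outside $N_t$. Then
$$
|\Sigma|\le Cs/\log^2n,\qquad s\le m\le C(s/\Lambda)^{d/(d-1)}. \tag{7.5}
$$
Given $s$, there are at most $e^{Cs/\log n}$ possible data $(\mathcal X,t,\Sigma,m)$. Fix these data and cut $\omega$ along the boundary of $N_t$. The crossing bonds and contacts cost at most $e^{C|\Sigma|}$.

*The part outside $N_t$.* Each component of $N_t$ has at least $D^{d-1}>|\Sigma|$ adjacent blocks, so one of them belongs to the exterior of $\omega$. Once the vertices in $N_t$ are removed, all of $N_t$ therefore belongs to the exterior. The remaining forest has at least $s$ exposed blocks. It satisfies the hypothesis of Lemma 7.1 for the set $\Sigma$, so the total weight of these forests is at most $e^{C|\Sigma|-s}$.

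*The part inside $N_t$.* Apart from the two ends of $\omega$, its ends lie in $\Sigma\cap N_t$. Each component of this set either contains an exposed block or is a whole component of $N_t\setminus N_{t-1}$. The latter set is a union of at most $(C\log n)^d$ boxes. So $\Sigma\cap N_t$ has at most $Cs(\log n)/D+(C\log n)^d$ components.

Translate the components of $N_t$, with their contents, into a row of separated cubes of side $D'$ in $\{x_1<0\}$ next to the origin. This preserves weights. Take a grid of coordinate lines with spacing $D'/\log^4n$ in the row. Join to this grid the origin, each translated component of $\Sigma\cap N_t$, and the ends of $\omega$ that have been kept. All ends now lie in a connected set of $q$ cells, where
$$
q\le C\Big(|\Sigma|+\frac{s\log n}D\,\frac{D'}{\log^4n}+D'\log^{4d}n\Big)\le\frac{Cs}{\log n},
$$
provided that $C_2$ is large. By Lemma 7.3 and (7.5), the total weight of the inside parts is at most
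$$
c_ne^{-\nu_cn}\exp\big(Cs/\log n+C_3s/\Lambda\big),
$$
where $C_3$ does not depend on $\Lambda$.

Choose $\Lambda=4C_3$. For large $n$, the three contributions bound the probability of a given value of $s$ by $e^{-s/2}$. Summing over $s\ge D$ and adding (7.3) proves Theorem 1.1(iii). ∎
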